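\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathcal W}
\newcommand{\EC}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\n}{\mathfrak n}
\newcommand{\vac}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{Parity sheaves and $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, in every characteristic, a Schur--Weyl duality between the
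tilting modules of a simply laced reductive group and the simple modules
of a $W$-algebra. In good characteristic it gives a Kazhdan--Lusztig
character formula for the $W$-algebra, with parity sheaves on the affine
Grassmannian in place of intersection cohomology.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Tilting modules and parity sheaves}
Let $k$ be an algebraically closed field of characteristic $p$. Fix a
positive definite even unimodular lattice $\Gamma$ of rank $d$, and an
irreducible root lattice $Q\subset\Gamma$ with $\Gamma/Q$ torsion free.
Let $\Phi$ be the set of vectors of squared length $2$ in $Q$, and let $G$
be the split reductive group with root datum $(\Gamma,\Phi,\Gamma,\Phi)$.
Its derived group is simply connected. Every simply laced type occurs:
take $\Gamma=E_8$ for $E_6$, $E_7$ and $E_8$, and $\Gamma=D_{8m}^+$ with
$8m>n+1$ for $A_n$ and $D_n$.

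Let $T\subset G$ be the maximal torus, $B=TU$ the Borel subgroup given by
a choice of positive roots, and $\Gamma^+$ the set of dominant weights.
For $\lambda\in\Gamma^+$ we have the Weyl module $\Delta(\lambda)$, the
induced module $\nabla(\lambda)$ and the indecomposable tilting module
$T(\lambda)$. On the affine Grassmannian of the complex dual group we have
the parity sheaf $\EC(\lambda)$ with coefficients in $k$. We write
$\EC(\lambda)_\nu$ for its stalk on the orbit labelled by
$\nu\in\Gamma^+$.

The next theorem is due to Juteau, Mautner and Williamson
\cite[Theorem 1.8, Corollary 4.1]{JMW} for $p$ above an explicit bound. It
was extended to all good primes by Mautner and Riche
\cite[Corollary 1.6]{MR}, and it holds for every reductive group.

\begin{thm}\label{thm-JMW}
If $p$ is good, then $\EC(\lambda)$ is perverse and corresponds to
$T(\lambda)$ under the geometric Satake equivalence. Moreover
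$\dim H^*(\EC(\lambda)_\nu)=\dim T(\lambda)_\nu$.
\end{thm}

For classical groups, Schur--Weyl and Howe dualities turn tilting
characters into decomposition numbers of a second algebra
\cite{Donkin,AR}. We construct such an algebra in a way that does not
depend on the type or on the characteristic.

\subsection{Lattice vertex algebras and $W$-algebras}
Let $V_\Z$ be Borcherds' integral form of the lattice vertex algebra of
$\Gamma$ (see \S\ref{subsec-form}), and put
$V=V_\Z\otimes k=\bigoplus_{n\ge0}V_n$. The group $G$ acts on $V$ by
automorphisms. We define
\[
 \W=V^G,\qquad F(\nu)=\text{the $\nu$-weight space of $V$},\qquad
 M(\mu)=F(\mu)\cap V^U
\]
for $\nu\in\Gamma$ and $\mu\in\Gamma^+$. Then $\W$ is a vertex algebra,
and the Fock modules $F(\nu)$ and their submodules $M(\mu)$ are
$\W$-modules. Concretely, $M(\mu)$ is the common kernel in $F(\mu)$ of all
positive divided powers of the screening operators $(e^\alpha)_{(0)}$, for
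$\alpha$ simple, and $\W=M(0)$. For a graded space $X$ we write
$\ch X=\sum_n(\dim X_n)q^n$. Then
\begin{equation}\label{eq-fock}
 \ch F(\nu)=\frac{q^{|\nu|^2/2}}{\varphi(q)^d},\qquad
 \varphi(q)=\prod_{n\ge1}(1-q^n).
\end{equation}

Over $\mathbb C$ the situation is well understood \cite{FKRW,DLM}. There
$\W$ is the principal $W$-algebra of $\Phi$, at central charge equal to
the rank of $\Phi$, tensored with the Heisenberg algebra of $Q^\perp$. The
$M(\mu)$ are simple, and $V=\bigoplus_\mu\Delta(\mu)\otimes M(\mu)$. By
Lusztig's theorem on weight multiplicities \cite{Lu83}, the multiplicities
in Fock modules are therefore stalk dimensions of intersection cohomology
complexes.

In characteristic $p$ the algebra $\W$ is the reduction of the integral
form $V_\Z^G$ of the complex $W$-algebra (Corollary~\ref{cor-M}). However,
complete reducibility fails, and the $M(\mu)$ need not be simple.

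\subsection{The duality}
The replacement for complete reducibility is the following result, proved
in Section~\ref{sec-tilting}.

\begin{thm}\label{thm-tilting}
In every characteristic, each $V_n$ is a tilting $G$-module. The module
$T(\lambda)$ is not a summand of $V_n$ for $n<|\lambda|^2/2$, and it is a
summand with multiplicity one for $n=|\lambda|^2/2$.
\end{thm}

Let $L(\lambda)$ be the multiplicity space of $T(\lambda)$ in $V$. This is
the quotient of $\Hom_G(T(\lambda),V)$ by the subspace of maps which are
not split injections. It is a $\W$-module, and its lowest graded piece is
a line in degree $|\lambda|^2/2$. In Section~\ref{sec-duality} we prove
our main result.

\begin{thm}\label{thm-main}
Let $p$ be arbitrary.
\begin{enumerate}
\item The $L(\lambda)$, for $\lambda\in\Gamma^+$, are pairwise
non-isomorphic simple $\W$-modules. Every simple subquotient of $V$ is one
of them.
\item The contravariant functor $\Hom_G(-,V)$, from finite-dimensional
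$G$-modules with a Weyl filtration to $\W$-modules, is exact and fully
faithful. It sends $\Delta(\mu)$ to $M(\mu)$.
\item We have
\[
 [M(\mu):L(\lambda)]=(T(\lambda):\nabla(\mu)),\qquad
 [F(\nu):L(\lambda)]=\dim T(\lambda)_\nu .
\]
\item If $p$ is good and $\nu\in\Gamma^+$, then
$[F(\nu):L(\lambda)]=\dim H^*(\EC(\lambda)_\nu)$, and
\begin{equation}\tag{$*$}
 \frac{q^{|\nu|^2/2}}{\varphi(q)^d}
 =\sum_{\lambda\ge\nu}\dim H^*(\EC(\lambda)_\nu)\cdot\ch L(\lambda).
\end{equation}
\end{enumerate}
\end{thm}

The system $(*)$ is unitriangular and finite in each degree, so it
determines every $\ch L(\lambda)$. In bad characteristic one uses (3)
instead: Riche and Williamson \cite{RW} showed that, for all $p$, the
numbers $(T(\lambda):\nabla(\mu))$ are values at $1$ of antispherical
$p$-Kazhdan--Lusztig polynomials.

\subsection{Applications and limitations}
The two operations on parity sheaves studied in \cite{JMW}, hyperbolic
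localization and convolution, become branching rules for vertex algebras
(Corollary~\ref{cor-branch}). The duality extends to groups which are not
simply laced (Corollary~\ref{cor-folded}). For weights in the lowest
alcove, $\ch L(\lambda)$ is an explicit alternating sum of theta series
divided by $\varphi(q)^d$ (Corollary~\ref{cor-theta}). In
Section~\ref{sec-q} we show that the grading on the stalks of
$\EC(\lambda)$ is visible on $F(\nu)$, through a filtration by
$\W$-submodules.

The information flows from tilting modules and parity sheaves to the
$W$-algebra. We do not obtain a new formula for tilting characters
themselves. We also treat only Fock modules of integral weight, at one
central charge, and we do not classify all simple $\W$-modules.

\subsection{Earlier work}
Deriving a modular Howe duality from a tilting module is the method of
Donkin \cite{Donkin} and Adamovich--Rybnikov \cite{AR}, and rests on
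Ringel's theory \cite{Ringel}. The form $V_\Z$ and its self-duality go
back to Borcherds \cite{Bo}; see also \cite{DG,McR}, and \cite{GL,MZ} for
recent work on its reduction modulo $p$. Our double centralizer theorem
is a version for group schemes of a theorem of Dong, Li and Mason
\cite{DLM} on compact groups. Their proof uses complete reducibility,
whereas ours uses the invariant bilinear form. Formula $(*)$ is parallel
to Soergel's description of the multiplicities in modular category
$\mathcal O$ \cite{So}.

\section{The lattice vertex algebra is tilting}\label{sec-tilting}

In this section we prove Theorem~\ref{thm-tilting}. We work over $\Z$, and
show that $V_\Z$ is self-dual and has a Weyl filtration.

\subsection{The integral form}\label{subsec-form}
The rational lattice vertex algebra $V_\Q$ is the tensor product of two
factors \cite{Bo,FLM}. One is the symmetric algebra on the elements
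$\gamma(-n)$, for $\gamma\in\Gamma\otimes\Q$ and $n\ge1$. The other is the
group algebra of $\Gamma$, twisted by signs, with basis $e^\beta$. The
degrees of $\gamma(-n)$ and $e^\beta$ are $n$ and $|\beta|^2/2$. We write
$Y(a,z)=\sum_r a_{(r)}z^{-r-1}$ and call the $a_{(r)}$ the modes of $a$.
If $a$ has degree $m$, then $a_{(r)}$ has degree $m-r-1$.

For $\gamma\in\Gamma$ put
\[
 H_\gamma(z)=\exp\Big(\sum_{n\ge1}\frac{\gamma(-n)}n z^n\Big),\qquad
 H^-_\gamma(z)=\exp\Big(-\sum_{n\ge1}\frac{\gamma(n)}n z^{-n}\Big).
\]
Then $Y(e^\beta,z)=H_\beta(z)H_\beta^-(z)e^\beta z^{\beta(0)}$, and
$H_\beta^-(z)$ acts on the symmetric algebra as the ring homomorphism
\begin{equation}\label{eq-annih}
 H_\gamma(w)\longmapsto(1-w/z)^{(\beta,\gamma)}H_\gamma(w).
\end{equation}

For a sublattice $A\subset\Gamma$, let $\Lambda_A$ be the ring generated
by the coefficients of the $H_\gamma(z)$ with $\gamma\in A$. Since
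$H_{\gamma+\delta}=H_\gamma H_\delta$, a basis $(\gamma_i)$ of $A$
identifies $\Lambda_A$ with a tensor power of the ring $\Lambda$ of
symmetric functions over $\Z$. The element $\gamma_i(-n)$ becomes the
$n$-th power sum in the $i$-th factor. Borcherds' form is
$V_\Z=\bigoplus_{\beta\in\Gamma}\Lambda_\Gamma e^\beta$. It contains the
vacuum $\vac$ and is closed under all products $a_{(r)}b$
\cite{Bo,DG,McR}.

For $\alpha\in\Phi$, the divided powers of the modes of $e^\alpha$
preserve $V_\Z$. We recall the reason. Put $D=\prod_{i<j}(z_i-z_j)$. For
$v\in V_\Z$ we have
\[
 Y(e^\alpha,z_1)\cdots Y(e^\alpha,z_s)v=D^2S,
\]
where $S$ is a symmetric Laurent series with coefficients in $V_\Z$.
Expand one factor $D$ as a sum over the symmetric group. As $DS$ is
antisymmetric, the coefficient of $(z_1\cdots z_s)^{-r-1}$ is a sum of
$s!$ equal terms.

The zero modes of the $e^\alpha$ and of the $\gamma(-1)$ give an action of
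$\Lie G_\Q$ by derivations which commute with the Virasoro algebra. By the
previous paragraph, the Chevalley group scheme $G_\Z$ acts on $V_\Z$ by
graded automorphisms. The weight space of weight $\nu$ is
$\Lambda_\Gamma e^\nu$, which gives \eqref{eq-fock}.

\subsection{Self-duality}
There is a unique symmetric bilinear form $\langle\,,\rangle$ on $V_\Q$
with $\langle\vac,\vac\rangle=1$ and
\begin{equation}\label{eq-invariant}
 \langle Y(a,z)u,v\rangle=
 \big\langle u,\,Y\big(e^{zL_1}(-z^{-2})^{L_0}a,\,z^{-1}\big)v\big\rangle
\end{equation}
\cite{Bo,FHL}. Distinct degrees are orthogonal, the adjoint of $L_{-1}$ is
$L_1$, and the adjoint of $\gamma(n)$ is $-\gamma(-n)$. We have
$\langle e^\beta,e^{\beta'}\rangle=\pm1$ if $\beta+\beta'=0$, and $0$
otherwise. The Lie algebra of $G$ acts by skew operators, so the form is
$G$-invariant.

\begin{lem}\label{lem-selfdual}
The form is unimodular on each graded piece of $V_\Z$. The operators
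$L_1^{(j)}=L_1^j/j!$ preserve $V_\Z$.
\end{lem}

\begin{proof}
Since $\Gamma$ is unimodular, it has bases $(\gamma_i)$ and $(\gamma'_i)$
with $(\gamma_i,\gamma'_j)=-\delta_{ij}$. Identify $\Lambda_\Gamma e^\beta$
with $\Lambda^{\otimes d}$ using the first basis, and
$\Lambda_\Gamma e^{-\beta}$ with $\Lambda^{\otimes d}$ using the second.
Up to sign, the pairing between them is then the tensor power of the Hall
inner product. Products of Schur functions are orthonormal for it, which
proves the first claim. The operator
$L_{-1}^j/j!:a\mapsto a_{(-j-1)}\vac$ preserves $V_\Z$. By unimodularity,
so does its adjoint.
\end{proof}

\subsection{Weyl filtrations}
For a coset $c\in\Gamma/Q$ put $V(c)=\bigoplus_{\beta\in c}\Lambda_Qe^\beta$.
By the theorem of Frenkel--Kac \cite{FK}, the modes of the $e^\alpha$, for
$\alpha\in\Phi$, make $V(c)\otimes\Q$ an irreducible integrable highest
weight module of level one for the affine Lie algebra of $\Phi$. These
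modes are the real root vectors of a Chevalley basis, and some
$e^{\beta_0}$ with $\beta_0\in c$ is a highest weight vector. The next
lemma is known (compare \cite{McR}).

\begin{lem}\label{lem-generate}
The lattice $V(c)$ is generated from $e^{\beta_0}$ by the divided powers of
the affine Chevalley generators.
\end{lem}

\begin{proof}
Let $N$ be the lattice so generated. By \S\ref{subsec-form} it lies in
$V_\Z\cap(V(c)\otimes\Q)=V(c)$. It is stable under the standard lifts of
the simple reflections. Every mode of $e^\alpha$ is conjugate under these
lifts to a Chevalley generator, up to sign, and so preserves $N$.

The lowest coefficient of $Y(e^\alpha,z)e^\beta$ is
$\pm e^{\alpha+\beta}$. Hence $N$ contains $e^\beta$ for every
$\beta\in c$. For roots $\alpha_1,\dots,\alpha_s$, the series
$Y(e^{\alpha_1},z_1)\cdots Y(e^{\alpha_s},z_s)e^\beta$ has coefficients in
$N$ and equals
\[
 \pm\prod_{i<j}(z_i-z_j)^{(\alpha_i,\alpha_j)}
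 \prod_i z_i^{(\alpha_i,\beta)}\cdot
 H_{\alpha_1}(z_1)\cdots H_{\alpha_s}(z_s)\,e^{\beta+\sum\alpha_i}.
\]
The scalar factor is a unit of $\Z((z_1))\cdots((z_s))$. Thus the
remaining series has coefficients in $N$. These coefficients span $V(c)$.
\end{proof}

\begin{prop}\label{prop-weyl}
Each graded piece of $V_\Z$ has a filtration by $G_\Z$-submodules whose
subquotients are integral Weyl modules.
\end{prop}

\begin{proof}
We first treat $V(c)$, using two results on canonical bases from
\cite{LuBook}.
\begin{enumerate}
\item[(a)] An irreducible integrable highest weight module of a quantized
Kac--Moody algebra has a canonical basis. It consists of bar-invariant
weight vectors, gives a crystal basis, and spans the lattice generated from
the highest weight vector by divided powers (\S14.4, \S19.3 and \S20.1).
\item[(b)] Consider a finite-dimensional module of finite type with a basis
that has these properties and spans a lattice stable under divided powers
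(a based module). It has a filtration, spanned by subsets of the basis,
whose subquotients are irreducible modules with their canonical bases
(\S27.1).
\end{enumerate}
Apply (a) to the quantum analogue of $V(c)\otimes\Q$. Each graded piece is
a finite-dimensional sum of weight spaces. It is stable under the
subalgebra obtained by omitting the affine node, and is a based module for
that subalgebra. Apply (b) and specialize the quantum parameter to $1$. By
Lemma~\ref{lem-generate} we obtain a Weyl filtration of each graded piece
of $V(c)$ for the derived group of $G$. It is a Weyl filtration for $G$,
because the centre of $G$ acts on $V(c)$ by a single character.

As $\Gamma/Q$ is torsion free, we may write $\Gamma=Q\oplus C$ as abelian
groups. Then $\Lambda_\Gamma=\Lambda_C\otimes\Lambda_Q$, and
$V_\Z=\bigoplus_c\Lambda_C\otimes V(c)$. Let $\alpha\in\Phi$. The
coefficients of $H_\alpha(z)$ lie in $\Lambda_Q$. By \eqref{eq-annih},
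$H^-_\alpha(z)$ changes a homogeneous element of $\Lambda_C$ only by terms
in $\Lambda_C$ of smaller degree. Hence the saturated sublattices
$(\Lambda_C)_{\le j}\otimes V(c)$ are $G_\Z$-stable. Their subquotients are
$(\Lambda_C)_j\otimes V(c)$, with trivial action on the first factor. Only
finitely many pairs $(c,j)$ contribute to each degree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tilting}]
By Proposition~\ref{prop-weyl}, $V_n$ has a Weyl filtration. By
Lemma~\ref{lem-selfdual} it is isomorphic to its dual. Hence it is
tilting.

By \eqref{eq-fock}, the weight $\lambda$ does not occur in $V_n$ for
$n<|\lambda|^2/2$, and it occurs once for $n=|\lambda|^2/2$. If
$\mu>\lambda$ are both dominant, then $|\mu|>|\lambda|$. So $\lambda$ is
maximal among the dominant weights of $V_{|\lambda|^2/2}$, and
$T(\lambda)$ splits off exactly once.
\end{proof}

Let $W$ be the Weyl group and $\rho$ the half-sum of the positive roots.

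\begin{cor}\label{cor-M}
We have $\W=V_\Z^G\otimes k$ and
\[
 \ch M(\mu)=\frac1{\varphi(q)^d}\sum_{w\in W}\sgn(w)\,
 q^{|\mu+\rho-w\rho|^2/2}.
\]
\end{cor}

\begin{proof}
By the universal property of Weyl modules,
$M(\mu)=\Hom_G(\Delta(\mu),V)$. Its dimension in degree $n$ is
$(V_n:\nabla(\mu))$, which is computed by \eqref{eq-fock} and Weyl's
character formula. In particular $\dim\W_n$ does not depend on $p$. Since
$V_\Z^G$ is saturated in $V_\Z$, the map $V_\Z^G\otimes k\to\W$ is
injective, and therefore bijective.
\end{proof}

\section{Double centralizers}\label{sec-duality}

In \S\S\ref{subsec-modes}--\ref{subsec-simple}, which do not use
Proposition~\ref{prop-weyl}, $K$ is any affine group scheme over $k$ acting
on $V$ by graded automorphisms which preserve the form. Such an action
commutes with $a\mapsto a_{(-j-1)}\vac$, and hence with its adjoint
$L_1^{(j)}$. We show that the modes of $V^K$ are dense in the commutant of
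$K$, and then deduce Theorem~\ref{thm-main}.

\subsection{Products of modes}\label{subsec-modes}
For $x=\sum_ia_i\otimes b_i\in V\otimes V$ and $r,s\in\Z$, put
\[
 x[r,s]=\sum_i(a_i)_{(r)}(b_i)_{(s)}\in\End(V),\qquad
 x_r=\sum_i(a_i)_{(r)}b_i\in V .
\]
If $x$ is $K$-invariant, then $x[r,s]$ commutes with $K$ and $x_r\in V^K$.
The following is an equivariant form of the usual associativity argument.

\begin{lem}\label{lem-assoc}
Let $x\in(V\otimes V)^K$ and $N\ge0$. On $V_{\le N}$, each $x[r,s]$ agrees
with a finite sum of modes of elements of $V^K$.
\end{lem}

\begin{proof}
Borcherds' identity reads
\begin{multline*}
 \sum_{j\ge0}\binom mj(a_{(l+j)}b)_{(m+s-j)}\\
 =\sum_{j\ge0}(-1)^j\binom lj
 \Big(a_{(l+m-j)}b_{(s+j)}-(-1)^l\,b_{(l+s-j)}a_{(m+j)}\Big).
\end{multline*}
Choose $m\ge0$ so large that $(a_i)_{(m+j)}$ kills $V_{\le N}$ for all $i$
and all $j\ge0$. Take $l=r-m$ and sum over $i$. On $V_{\le N}$ we obtain
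\[
 x[r,s]=\sum_{j=0}^m\binom mj(x_{r-m+j})_{(m+s-j)}
 -\sum_{j\ge1}(-1)^j\binom{r-m}j\,x[r-j,s+j].
\]
For $s$ large, $x[r,s]$ kills $V_{\le N}$ whatever $r$ is. The lemma
follows by descending induction on $s$.
\end{proof}

\subsection{Density}

\begin{thm}\label{thm-density}
Let $f\in\Hom_K(V_m,V_n)$ and $N\ge m$. There is a finite sum of modes of
elements of $V^K$ which equals $f$ on $V_m$ and vanishes on $V_j$ for all
$j\le N$ with $j\ne m$.
\end{thm}

\begin{proof}
Take $u=\vac$ in \eqref{eq-invariant}. For $a,v\in V_m$ we get
\begin{equation}\label{eq-pairing}
 (-1)^m\sum_{j=0}^m\big(L_1^{(j)}a\big)_{(2m-j-1)}v=\langle a,v\rangle\vac .
\end{equation}
By Lemma~\ref{lem-selfdual} this identity holds over $\Z$, and hence over
$k$.

Let $(v_i)$ and $(v^i)$ be dual bases of $V_m$. The tensors
$x^j=\sum_if(v_i)\otimes L_1^{(j)}v^i$ are $K$-invariant. Put
\[
 O(f)=(-1)^m\sum_{j=0}^mx^j[-1,\,2m-j-1].
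\]
This operator commutes with $K$ and has degree $n-m$. In each of its terms,
the mode that is applied first has degree $-m$. Hence $O(f)$ kills $V_j$
for $j<m$. For $v\in V_m$, equation \eqref{eq-pairing} gives
\[
 O(f)v=\sum_i\langle v^i,v\rangle\,f(v_i)_{(-1)}\vac=f(v).
\]

It remains to correct $O(f)$ in degrees $m+1,\dots,N$. Put $O_m=O(f)$, and
for $m<j\le N$ put $O_j=O_{j-1}-O(O_{j-1}|_{V_j})$. This step changes
nothing in degrees below $j$, and $O_j$ vanishes on $V_j$. Thus $O_N$ has
the required restriction to $V_{\le N}$. By Lemma~\ref{lem-assoc} it agrees
there with a finite sum of modes of elements of $V^K$.
\end{proof}

\subsection{Simple modules and reciprocity}\label{subsec-simple}
Let $\CC_K$ be the full subcategory of $V^K$-modules consisting of the
subquotients of finite direct sums of copies of $V$. For $X\in\CC_K$ and
$L$ simple, let $[X:L]$ be the supremum, over all finite filtrations of
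$X$, of the number of subquotients isomorphic to $L$.

Let $I$ be an indecomposable summand of the $K$-module $V_n$, for some $n$.
Choose an idempotent $e_I\in\End_K(V_n)$ with image $I$, and extend it by
zero to $V$. Let $L_K(I)$ be the quotient of $\Hom_K(I,V)$ by the maps
which are not split injections. Since $\Hom_K(I,V)\subset I^*\otimes V$,
this is an object of $\CC_K$. Its dimension in degree $m$ is the
multiplicity of $I$ as a summand of $V_m$.

\begin{prop}\label{prop-simple}
\begin{enumerate}
\item The $L_K(I)$, with $I$ taken up to isomorphism, form a complete list
of pairwise non-isomorphic simple objects of $\CC_K$.
\item For $X\in\CC_K$ we have
\[
 \Hom_{V^K}(\Hom_K(I,V),X)=e_IX,\qquad [X:L_K(I)]=\dim e_IX,
\]
and $\ch X=\sum_I[X:L_K(I)]\ch L_K(I)$.
\item Let $K'\subset K$ be a closed subgroup scheme, and let $J$ be an
indecomposable summand of $V$ for $K'$. Then $[L_{K'}(J):L_K(I)]$ is the
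multiplicity of $J$ as a summand of $I|_{K'}$.
\end{enumerate}
\end{prop}

\begin{proof}
The algebra $E=\bigoplus_{m,n}\Hom_K(V_m,V_n)$ acts on $V$. By
Theorem~\ref{thm-density}, elements of $E$ and sums of modes of $V^K$ have
the same restrictions to each $V_{\le N}$. Any finite set of vectors lies
in bounded degrees. Hence $V^K$-submodules of $V^{\oplus s}$ are the same
as $E$-submodules. Likewise, a linear map between objects of $\CC_K$ is
$V^K$-linear if and only if it is $E$-linear. In particular, all
submodules and morphisms are graded.

Write $e=e_I$. The module $\Hom_K(I,V)=Ee$ represents the exact functor
$X\mapsto eX$. The ring $eEe=\End_K(I)$ is local with residue field $k$.
So $Ee$ has a unique maximal submodule, consisting of the maps which are
not split injections, and $L_K(I)$ is simple. The space $e_{I'}L_K(I)$ has
dimension $1$ if $I'\cong I$, and is zero otherwise. Now the identity of
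$V_n$ is a sum of primitive idempotents, of which $\dim L_K(I)_n$ have
image isomorphic to $I$. So every simple object is a quotient of some
$Ee_I$, which proves (1). The same decomposition gives
$\dim X_n=\sum_I\dim(e_IX)\dim L_K(I)_n$.

By exactness, $[X:L_K(I)]\le\dim eX$. Conversely, choose a composition
series $(Y_i)$ of the $eEe$-module $eX$. Its factors are one-dimensional,
and each $EY_i/EY_{i-1}$ is a non-zero quotient of $Ee$. It therefore has
$L_K(I)$ as a quotient. This proves (2).

Finally, $e_IL_{K'}(J)$ is the quotient of $\Hom_{K'}(J,I)$ by the maps
which are not split injections. So (3) follows from (2).
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Theorem~\ref{thm-tilting}, the indecomposable summands of $V$ for $G$
are exactly the $T(\lambda)$, and $L(\lambda)=L_G(T(\lambda))$. So (1) is
Proposition~\ref{prop-simple}(1).

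The idempotent $e_{T(\lambda)}$ sends $F(\nu)$ onto $T(\lambda)_\nu$. It
sends $M(\mu)$ onto $\Hom_G(\Delta(\mu),T(\lambda))$, a space of dimension
$(T(\lambda):\nabla(\mu))$. Proposition~\ref{prop-simple}(2) now gives (3)
and, together with Theorem~\ref{thm-JMW}, also (4).

For (2), write $\Psi=\Hom_G(-,V)$. This functor is exact on modules with a
Weyl filtration, because $\Ext^1_G(\Delta(\mu),V_n)=0$. Let $N$ and $N'$
have Weyl filtrations. If $N$ is tilting, then
\begin{equation}\label{eq-ff}
 \Hom_G(N',N)\longrightarrow\Hom_\W(\Psi N,\Psi N')
\end{equation}
is bijective by Proposition~\ref{prop-simple}(2). In general there is an
exact sequence $0\to N\to T^0\to T^1$, with $T^0$ and $T^1$ tilting, in
which both cokernels have Weyl filtrations \cite{Ringel}. Then
$\Psi T^1\to\Psi T^0\to\Psi N\to0$ is exact. Each side of \eqref{eq-ff} is
thus the kernel of the map between the corresponding spaces for $T^0$ and
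$T^1$, so \eqref{eq-ff} is bijective.
\end{proof}

\subsection{Restriction, convolution and folding}
Let $G'\subset G$ be a Levi subgroup containing $T$. Tilting modules are
preserved by restriction to $G'$ and by tensor products \cite{Mathieu}. So
$V$ is tilting for $G'$, and $V\otimes V$ is tilting for $G$. Let $L'(\mu)$
and $L^{(2)}(\nu)$ be the multiplicity spaces of their indecomposable
summands of highest weights $\mu$ and $\nu$.

\begin{cor}\label{cor-branch}
The spaces $L'(\mu)$ and $L^{(2)}(\nu)$ are simple modules for $V^{G'}$ and
$(V\otimes V)^G$ respectively. If $p$ is good, then:
\begin{enumerate}
\item $[L'(\mu)|_\W:L(\lambda)]$ is the multiplicity of the parity sheaf
labelled by $\mu$ in the shifted hyperbolic localization of $\EC(\lambda)$
associated with $G'$;
\item $[L^{(2)}(\nu)|_{\W\otimes\W}:L(\lambda)\otimes L(\mu)]$ is the
multiplicity of $\EC(\nu)$ in the convolution $\EC(\lambda)\star\EC(\mu)$.
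\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop-simple} to $G'\subset G$. Apply it also to the
diagonal $G\subset G\times G$, acting on the lattice vertex algebra
$V\otimes V$ of $\Gamma\oplus\Gamma$. The two multiplicities are those of
indecomposable summands in $T(\lambda)|_{G'}$ and in
$T(\lambda)\otimes T(\mu)$. Under the Satake equivalence, these operations
are shifted hyperbolic localization and convolution \cite[\S1.2]{JMW}. We
conclude by Theorem~\ref{thm-JMW}.
\end{proof}

A simply connected group $H$ of type $C_n$, $B_n$, $F_4$ or $G_2$ is the
fixed subgroup of a graph automorphism of the derived group of $G$, where
$\Phi$ has type $A_{2n-1}$, $D_{n+1}$, $E_6$ or $D_4$ respectively. In
every characteristic, restriction to $H$ preserves good filtrations
\cite{Brundan,vdK}.

\begin{cor}\label{cor-folded}
The simple subquotients of the $V^H$-module $V$ are the multiplicity spaces
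$L_H(\lambda)$ of all the indecomposable tilting $H$-modules
$T_H(\lambda)$. The multiplicity of $L_H(\lambda)$ in the $\nu$-weight
space of $V$ for $H$ is $\dim T_H(\lambda)_\nu$.
\end{cor}

\begin{proof}
Each $V_n$ is self-dual and has a good filtration for $H$, so it is
tilting. Since $Q$ is primitive in the unimodular lattice $\Gamma$, the
latter surjects onto the weight lattice of $\Phi$. Thus every dominant
weight $\lambda$ of $H$ is the restriction of some
$\tilde\lambda\in\Gamma^+$. Then $T(\tilde\lambda)|_H$ is tilting of
highest weight $\lambda$, and so has $T_H(\lambda)$ as a summand. Now apply
Proposition~\ref{prop-simple} with $K=H$.
\end{proof}

\subsection{The lowest alcove}

\begin{cor}\label{cor-theta}
If $0<(\lambda+\rho,\alpha)<p$ for all positive roots $\alpha$, then
\[
 \ch L(\lambda)=\frac1{\varphi(q)^d}\sum_{\beta\in Q}\sum_{w\in W}
 \sgn(w)\,q^{|\lambda+\rho+p\beta-w\rho|^2/2}.
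\]
\end{cor}

\begin{proof}
For such $\lambda$, the multiplicity of $T(\lambda)$ in a tilting module
$N$ is $\sum_x\sgn(x)(N:\nabla(x\cdot\lambda))$, summed over the
$x\in W\ltimes pQ$ for which $x\cdot\lambda$ is dominant \cite{AP}. There
is exactly one such $x$ in the left $W$-orbit of each translation by
$p\beta$. The expression for $\ch M(\mu)$ in Corollary~\ref{cor-M} makes
sense for all $\mu\in\Gamma$, and is alternating under the dot action of
$W$. The formula follows.
\end{proof}

\begin{remark}
Let $\Gamma=Q=E_8$ and $p=31$, and let $\theta$ be the highest root. The
only dominant weights linked to $0$ with $|\mu|^2\le8$ are $0$ and
$2\theta$. Hence
\[
 \ch\W=1+q^2+q^3+2q^4+\cdots,\qquad \ch L(0)=1+q^2+q^3+q^4+\cdots.
\]
This agrees with the Virasoro algebra. Its vacuum determinant in degree $4$
has the factor $5c+22$, which equals $2\cdot31$ at $c=8$. Under the
duality, this null vector corresponds to the reducibility of
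$\Delta(2\theta)$ modulo $31$, noted in the treatment of $E_8$ in
\cite{JMW}.
\end{remark}

\section{$q$-Characters and Fock modules}\label{sec-q}

In this section $p$ is good. In \cite[\S4]{JMW} the graded dimension of
$H^*(\EC(\lambda)_\nu)$ is used to define a $q$-character of $T(\lambda)$.
We realize it on $F(\nu)$. The argument is Brylinski's \cite{Bryl}, with
her filtration defined through the group $U$ rather than a principal
nilpotent element. For earlier results in positive characteristic, see Liu
\cite{Liu}.

Let $\n=\Lie U$. Roots are primitive vectors of $\Gamma$, so we may fix
$h\in\Lie T$ on which no root vanishes. Then $u\mapsto\Ad(u)h$ is an
isomorphism of varieties $U\to h+\n$ \cite[\S13.3]{Ja}. For a $G$-module
$N$, filter $N_\nu$ by declaring that $v$ has degree at most $i$ if the
polynomial map
\[
 h+\n\to N,\qquad \Ad(u)h\mapsto uv
\]
has degree at most $i$. This filtration is preserved by all
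$G$-homomorphisms. On $F(\nu)$ it is therefore a filtration by
$\W$-submodules.

\begin{thm}
For $\lambda,\nu\in\Gamma^+$ and $i\ge0$,
\[
 [\gr_iF(\nu):L(\lambda)]=\dim H^{-(\nu,2\rho)-2i}(\EC(\lambda)_\nu).
\]
\end{thm}

\begin{proof}
Put $N=T(\lambda)$. By Proposition~\ref{prop-simple}(2), the left side is
$\dim\gr_iN_\nu$. As a $B$-variety, $h+\n$ is $B/T$. Evaluation at $h$
therefore gives a filtered isomorphism
\[
 \big(N\otimes k_{-\nu}\otimes k[h+\n]\big)^B\cong N_\nu,
\]
where $k[h+\n]$ is filtered by degree, with subquotients $S^i\n^*$.

For $p$ good and $\nu$ dominant, the bundle on $G/B$ induced from
$k_{-\nu}\otimes S^i\n^*$ has no higher cohomology, and its space of
sections has a good filtration \cite[Theorems 2 and 7]{KLT}. Since $N^*$
has a Weyl filtration, it follows that
$H^j(B,N\otimes k_{-\nu}\otimes S^i\n^*)=0$ for $j>0$. Hence
\[
 \gr_iN_\nu=(N\otimes k_{-\nu}\otimes S^i\n^*)^B,
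\]
and the dimension of this space is an Euler characteristic.

Let $\mathcal P_i(\gamma)$ be the number of multisets of $i$ positive roots
with sum $\gamma$. Weyl's formula now gives
\[
 \dim\gr_iN_\nu=\sum_\mu(N:\nabla(\mu))
 \sum_{w\in W}\sgn(w)\,\mathcal P_i(w\cdot\mu-\nu).
\]
The inner sum is the $i$-th coefficient of Lusztig's $q$-analogue of weight
multiplicity. By \cite{Lu83,Kato}, it is the dimension in degree
$-(\nu,2\rho)-2i$ of the stalk at $\nu$ of the characteristic zero
intersection cohomology complex $\mathrm{IC}(\mu)$. Finally, by
Theorem~\ref{thm-JMW} and \cite[Remark 4.2]{JMW}, the graded stalk
dimensions of $\EC(\lambda)$ are those of
$\bigoplus_\mu\mathrm{IC}(\mu)^{\oplus(N:\nabla(\mu))}$.
\end{proof}

\end{document}
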